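# Lower Bounds for Bipartite Formulas and Algebraic Branching Programs using List Rank and Projective Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

Projective dimension, introduced by Pudlák and Rödl (1992), is a graph parameter that bounds branching program size and formula size from below. Two barriers limit this approach. No explicit graph on $2^n+2^n$ vertices is known to have projective dimension $\omega(n)$. The bitwise decomposable variant of Dinesh, Koroth and Sarma (2016) has lower bounds only as strong as Nechiporuk's counting. We cross each barrier in a neighbouring model.

**(a)** As our main result, we prove the first super-linear lower bound for an explicit graph against bipartite formulas with arbitrary gates. The graph joins two strings when their Hamming distance is at most $n/2$. It needs size $n\cdot 2^{\Omega(\log^{1/5}n)}$ over the full binary basis, and size $\omega(n)$ over every finite basis.

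**(b)** The proof uses a parameter that we call *list rank*. A bipartite formula of size $S$ has list rank $2^{o(S)}$, whereas the above graph has list rank $2^{\Omega(n)}$.

**(c)** We define a decomposable projective dimension for polynomials. We show that an explicit polynomial of degree $d$ in $O(n)$ variables has algebraic branching program size $\Theta(n^{3/2}d/\log^2 n)$, where each edge reads one variable. For $d=\Theta(n)$, earlier bounds were at most quadratic.

The corresponding problems for general Boolean branching programs remain open.

## 1 Introduction

A super-polynomial lower bound on the branching program size of a function in $\mathsf P$ would separate $\mathsf P$ from $\mathsf L$. The strongest bound known for an explicit function is still $\Omega(n^2/\log^2 n)$, which Nechiporuk [Nec66] obtained by counting subfunctions.

Graph complexity [PRS88, Raz90, PR92] offers a different route. A function $f:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ is viewed as a bipartite graph, so each side may preprocess its own input for free. The *projective dimension* $\mathsf{pd}_{\mathbb F}(f)$ is the least $D$ such that the vertices can be given subspaces of $\mathbb F^D$, with $f(x,y)=1$ exactly when the subspaces of $x$ and $y$ share a non-zero vector. It is a lower bound on branching program size [PR92]. The study of this parameter by Dinesh, Koroth and Sarma [DKS16] leaves two barriers.

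The first is the *linear barrier*: no explicit $f$ is known to have $\mathsf{pd}(f)=\omega(n)$. A *bipartite formula* is a formula each of whose leaves is an arbitrary function of $x$ alone or of $y$ alone. Let $\mathsf{bfsize}(f)$ be the least number of leaves when all binary gates are allowed. Since $\mathsf{pd}_{\mathbb F_2}(f)=O(\mathsf{bfsize}(f))$ (Proposition 2.1), crossing the barrier over $\mathbb F_2$ requires a super-linear bound on $\mathsf{bfsize}$. To our knowledge, even this has been open since the model was introduced in [PRS88]. Tal [Tal17] proved a nearly quadratic bound for De Morgan gates, and [KKLMO20] extended it to stronger leaves. These proofs approximate the formula by a real polynomial and fail once internal XOR gates are present. Indeed, Tal's hard function, inner product, then has linear size.

The second is the *counting barrier*. In the bitwise decomposable projective dimension of [DKS16], the subspace of an input is a sum of subspaces attached to its bits. This parameter is polynomially equivalent to branching program size. Its known lower bounds count subspaces and stop at Nechiporuk's bound. The authors suggest using linear-algebraic structure to improve on the count.

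**Our Results:** Let $\mathsf{HAM}_n(x,y)=1$ if and only if the Hamming distance between $x$ and $y$ is at most $n/2$.

**Theorem 1.1 (Main Result).** *We have*
$$\mathsf{bfsize}(\mathsf{HAM}_n)\ge n\cdot 2^{\Omega(\log^{1/5}n)}.$$
*This remains true if the leaves may be any functions of $(x,y)$ whose matrices have rank $n^{O(1)}$ over $\mathbb F_2$. For every fixed $k$, bipartite formulas with arbitrary gates of fan-in at most $k$ need size $\omega(n)$.*

The classical super-linear bounds for threshold functions, such as [FMP82], simplify a formula by restricting variables. This does not simplify a bipartite leaf. We instead use decision lists [Riv87] whose tests are matrices. The least total rank of such a list is the *list rank* $\mathsf{lr}(f)$ (Definition 3.1).

**Theorem 1.2.** *For all large $n$, $\mathsf{lr}(\mathsf{HAM}_n)>2^{n/200}$.*

With tests of rank one, these lists are the rectangle overlays of [PSS14], and we follow the row and column deletion argument used for overlays [IW10, PSS14]. We combine it with two known ideas: codes give large induced matchings [AMS12], and sparse matrices of low rank have large zero submatrices [GL14]. The link to formulas is the following theorem.

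**Theorem 1.3.** *Every formula with $S$ leaves over the full binary basis equals a decision list whose tests are $\mathbb F_2$-polynomials in the leaves, of degree at most $S/2^{\Omega(\log^{1/5}S)}$. For gates of any fixed fan-in, degree $o(S)$ suffices.*

The degree here is a hereditary form of algebraic immunity [CM03], or of the degree of a certifying polynomial [KS18].

We cross the counting barrier for algebraic branching programs. Let $n=2^\ell$, $m=\lfloor n/\ell\rfloor$ and $\Delta\ge1$. In analogy with Andreev's function [And87], define
$$F=\sum_{I\subseteq[\ell]}x_I\prod_{i\in I}w_i,\qquad\text{where } w_i=\sum_{j=1}^m z_{ij}^{\Delta}. \tag{1}$$
This polynomial has at most $2n$ variables and degree $d=\ell\Delta+1$. Definition 5.1 introduces a *coordinate-wise decomposable projective dimension* $\mathsf{cpd}$, which depends only on the zero set of a polynomial.

**Theorem 1.4.** *Over every field, the algebraic branching program size of $F$ is $\Theta(n^{3/2}d/\log^2n)$. If the characteristic is zero or exceeds $n^2d^2$, then $\mathsf{cpd}(F)$ has the same order.*

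Our programs need not be layered, and each edge reads at most one variable. In this model, Nechiporuk's method gives $\Omega(n^{3/2}/\log n)$ [KW93, HJ25], and the sum of the individual degrees gives at most $O(nd)$. Quadratic bounds for $\sum_i x_i^n$ are known even with affine labels, both for layered programs [CKSV22] and for determinants [She26, KV26]. A cubic bound is known for the permanent [OAI26]. All of these are $O(nd+n^{3/2})$ in terms of the number of variables and the degree. For $d=\Theta(n)$, Theorem 1.4 gives $n^{5/2}/\log^2n$.

The proof takes derivatives with respect to the variables outside a block, in the spirit of Kalorkoti [Kal85]. It then multiplies them by monomials, as in the method of shifted partial derivatives [Kay12].

## 2 Preliminaries

Logarithms are to base 2. In Sections 3 and 4, ranks and polynomials are over $\mathbb F_2$. The *density* of a matrix is its fraction of non-zero entries.

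The size $|\Phi|$ of a formula is its number of leaves. A binary gate that depends on both inputs is either of *AND type*, $(A+a)(B+b)+c$, or of *XOR type*, $A+B+c$, for constants $a,b,c$. A formula is *De Morgan* if all its gates are of AND type. Constants and unary gates are absorbed into neighbouring gates. The *certificate complexity* $C(\Phi)$ is the maximum, over all inputs, of the least number of input values that force the output.

An *algebraic branching program* is a directed acyclic graph with a source and a sink. Each edge is labelled by a constant or by an affine function of one variable. The program computes the sum, over all source-to-sink paths, of the product of the labels. Its size is the number of non-constant edges.

**Proposition 2.1.**
1. *$\mathsf{pd}_{\mathbb F_2}(f)=O(\mathsf{bfsize}(f))$.*
2. *If $|\mathbb F|\ge n$, then $\mathsf{pd}_{\mathbb F}(\mathsf{HAM}_n)\le 2n$.*

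*Proof.* (1) An arithmetic formula of size $S$ is the determinant of a matrix of order $O(S)$ whose entries are leaves or constants [Val79]. Hence $1+f(x,y)=\det(A_x+B_y)$ for matrices of order $O(\mathsf{bfsize}(f))$. Assign $\{(v,A_xv)\}$ to $x$ and $\{(v,B_yv)\}$ to $y$.

(2) Let $G$ be an $n\times(\lfloor n/2\rfloor+1)$ Vandermonde matrix with distinct nodes. On both sides, assign $\{(v,\mathrm{diag}(x)Gv)\}$ to the string $x$. Two such subspaces meet non-trivially exactly when the rows of $G$ at the differing positions have a common non-zero kernel vector. This happens exactly when there are at most $\lfloor n/2\rfloor$ such rows. ∎

Thus projective dimension over large fields cannot prove Theorem 1.1.

## 3 List Rank

**Definition 3.1 (List Rank).** A *rank list* for $f$ is a sequence $(M_1,b_1),\dots,(M_p,b_p)$ of $2^n\times2^n$ matrices and bits with the following property. For every $(x,y)$, some $M_t(x,y)$ equals 1, and the first such $t$ has $b_t=f(x,y)$. The *list rank* $\mathsf{lr}(f)$ is the minimum of $\sum_t\operatorname{rank}M_t$ over all rank lists for $f$.

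We first show that a matrix of low rank on whose support $\mathsf{HAM}_n$ is constant must be very sparse.

**Lemma 3.2.** *Let $M$ have rank at most $R$. Suppose that $\mathsf{HAM}_n$ is constant on the non-zero entries of $M$. Then $M$ has density at most $e^{-n/50}+R\,2^{-n/8}$.*

*Proof.* After complementing $y$ if necessary, every non-zero entry is at distance at most $n/2$. By Hoeffding's inequality, the pairs at distance less than $0.4n$ have density at most $e^{-n/50}$.

Fix $z$ with $0.4n\le|z|\le n/2$, and choose $\lceil n/2\rceil$ coordinates on which $z$ is zero. By the Gilbert–Varshamov bound, these coordinates support a linear code $\mathcal C$ of minimum distance greater than $0.1n$ with
$$|\mathcal C|\ge 2^{(1-H(1/5))n/2}\ge2^{n/8},$$
where $H$ is the binary entropy function.

For distinct $c,c'\in\mathcal C$, the distance between $x+c$ and $x+z+c'$ is $|z|+|c+c'|>n/2$. So the submatrix with rows $x+\mathcal C$ and columns $x+z+\mathcal C$ is diagonal, and it has at most $R$ non-zero entries.

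As $x$ ranges over the cosets of $\mathcal C$, these diagonals partition the pairs with sum $z$. Hence at most an $R/|\mathcal C|$ fraction of those pairs are non-zero entries of $M$. ∎

**Lemma 3.3.** *A matrix of rank at most $R$ and density at most $\delta$ becomes zero after deleting at most a $\sqrt{R\delta}$ fraction of its rows and at most a $\sqrt{R\delta}$ fraction of its columns.*

*Proof.* Delete the rows of density greater than $\sqrt{\delta/R}$. They form at most a $\sqrt{R\delta}$ fraction of the rows. Choose at most $R$ of the remaining rows that span all of them. Delete every column in which a chosen row is non-zero. ∎

*Proof of Theorem 1.2.* Suppose there is a rank list of total rank at most $R=2^{n/200}$. After discarding zero matrices, it has length $p\le R$. Put $\delta=e^{-n/50}+R\,2^{-n/8}$.

We process the list in order, maintaining a submatrix on which all earlier tests vanish. Restrict $M_t$ to this submatrix and set its other entries to zero. This does not increase the rank, and $\mathsf{HAM}_n=b_t$ on all the remaining non-zero entries. By Lemmas 3.2 and 3.3, we can make $M_t$ vanish by deleting at most a $\sqrt{R\delta}$ fraction of all rows and of all columns.

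In total we delete at most a $\sqrt{R^3\delta}=o(1)$ fraction on each side. Some pair survives, and no test is non-zero on it. This is a contradiction. ∎

## 4 List Degree of Formulas

In this section the leaves of a formula are regarded as distinct variables.

**Definition 4.1 (List Degree).** Let $\Phi$ be a function on $\{0,1\}^S$, and let $V\subseteq\{0,1\}^S$ be non-empty. A polynomial $q$ *settles* $\Phi$ on $V$ if the set $\{v\in V:q(v)=1\}$ is non-empty and $\Phi$ is constant on it. The *list degree* $\mathsf{ld}(\Phi)$ is the least $\lambda$ such that $\Phi$ is settled on every non-empty $V$ by a polynomial of degree at most $\lambda$.

### 4.1 Properties of List Degree

**Proposition 4.2.**
1. *$\mathsf{ld}(\Phi)\le\deg\Phi$ and $\mathsf{ld}(\Phi)\le C(\Phi)$.*
2. *If $\Phi(u)=h(g_1(u),\dots,g_r(u),u)$, then $\mathsf{ld}(\Phi)\le\sum_i\mathsf{ld}(g_i)+\max_{b\in\{0,1\}^r}\mathsf{ld}(h(b,\cdot))$.*
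3. *If every $g_i$ has degree at most $w$, then $\mathsf{ld}(h(g_1,\dots,g_r))\le w\cdot\mathsf{ld}(h)$.*
4. *A conjunction of literals has list degree at most 1.*

*Proof.* (1) Pick $v\in V$. Use the indicator of $\Phi=\Phi(v)$, or the indicator of a smallest certificate for $v$.

(2) Settle $g_1$ on $V$, then settle $g_2$ on the resulting subset, and continue. The $g_i$ now have constant values $b$. Settle $h(b,\cdot)$, and multiply all the polynomials used.

(3) Settle $h$ on the image of $V$ under $(g_1,\dots,g_r)$, and compose.

(4) If some literal is false somewhere on $V$, use its negation. Otherwise use $q=1$. ∎

**Lemma 4.3.** *A function $\Phi$ on $S$ variables with $\mathsf{ld}(\Phi)\le\lambda$ equals a decision list with tests of degree at most $\lambda$. If $f=\Phi(g_1,\dots,g_S)$ and each $g_i$ has rank at most $r$, where $r\ge1$, then*
$$\mathsf{lr}(f)\le\Big(\sum_{j\le\lambda}\binom Sj r^j\Big)^2 .$$

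*Proof.* Start with $V_1=\{0,1\}^S$. Let $q_t$ settle $\Phi$ on $V_t$, and obtain $V_{t+1}$ by removing the points where $q_t=1$. Continue until no point is left. This gives the decision list.

Each $q_t$ is non-zero at a point where all earlier tests vanish. So the tests are linearly independent, and there are at most $\sum_{j\le\lambda}\binom Sj$ of them. Rank is submultiplicative under entrywise products. Therefore each matrix $q_t(g_1,\dots,g_S)$ has rank at most $\sum_{j\le\lambda}\binom Sjr^j$. ∎

Our upper bounds on list degree analyse a smallest counterexample. A *class* below means either the De Morgan formulas or the formulas of fan-in at most $k$.

**Lemma 4.4.** *Let $\gamma>0$ and $s\ge0$. Let $\Phi$ be a smallest formula in a class with $\mathsf{ld}(\Phi)>\gamma|\Phi|+s$. Then $|\Phi|>s$, and the following hold.*

*(a) Every subformula $\Psi$ has $\mathsf{ld}(\Psi)>\gamma|\Psi|$.*

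*(b) If the top gate of a subformula $\Psi$ is of AND type, then both its children have size greater than $\gamma|\Psi|$.*

*Proof.* The first claim follows from $\mathsf{ld}(\Phi)\le|\Phi|$.

Suppose (a) fails for $\Psi$. Settle $\Psi$ and replace it by its value. By Proposition 4.2(2) and minimality,
$$\mathsf{ld}(\Phi)\le\gamma|\Psi|+\gamma(|\Phi|-|\Psi|)+s,$$
a contradiction.

Suppose a child $A$ violates (b), and fix $V$. If some point of $V$ gives $A$ the value that forces the gate, then $A$ or $1+A$ settles $\Psi$. Its degree is at most $|A|\le\gamma|\Psi|$, and we finish as in (a). Otherwise $A$ is constant on $V$, so $\Phi$ agrees on $V$ with a smaller formula. In both cases $\Phi$ is settled on $V$ with degree at most $\gamma|\Phi|+s$, a contradiction. ∎

The next lemma finds a subformula in which a given complexity measure is nearly additive.

**Lemma 4.5.** *Let $\kappa\ge2$ be a power of two, and let $L,t\ge1$. Suppose $|\Phi|\ge tL^{3\log\kappa}$. Let $c$ be a function satisfying $|A|/\kappa<c(A)\le|A|$ for every subformula $A$ of $\Phi$. Then some subformula $\Psi$ with $|\Psi|\ge t$ has the following property. If $A_1,\dots,A_r$ are subformulas of size at least $|\Psi|/L$ and $c(\Psi)\le\sum_i c(A_i)$, then $\sum_i|A_i|\ge\frac34|\Psi|$.*

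*Proof.* For $0\le j\le3\log\kappa$, let $\delta_j$ be the maximum of $c(A)/|A|$ over the subformulas with $|A|\ge tL^j$. All these numbers lie in $(1/\kappa,1]$. Since $(3/4)^3<1/2$, some $j$ has $\delta_{j+1}\ge\frac34\delta_j$.

Let $\Psi$ attain $\delta_{j+1}$. Each $A_i$ has size at least $tL^j$, so
$$\delta_{j+1}|\Psi|=c(\Psi)\le\delta_j\sum_i|A_i|. \qquad∎$$

### 4.2 Binary Gates

We treat De Morgan formulas first, using certificate complexity as the measure.

**Lemma 4.6.** *For every power of two $\kappa$, every De Morgan formula satisfies $\mathsf{ld}(\Phi)\le|\Phi|/\kappa+2^{O(\log^3\kappa)}$.*

*Proof.* We induct on $\log\kappa$. For $\kappa=1$, the additive term 1 suffices. Assume that $\mathsf{ld}(A)\le2|A|/\kappa+s_0$ for every De Morgan formula $A$, where $s_0\ge1$. Put
$$\mu=4\kappa,\qquad L=\mu\kappa,\qquad t=4\kappa Ls_0,\qquad s=tL^{3\log\kappa}.$$
We show that $\mathsf{ld}(\Phi)\le|\Phi|/\kappa+s$. Since $\log s=\log s_0+O(\log^2\kappa)$, this proves the lemma.

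Let $\Phi$ be a smallest counterexample. By Lemma 4.4(a) and Proposition 4.2(1), we may apply Lemma 4.5 with $c=C$. Let $\Psi$ be the subformula it gives.

Call the maximal subformulas of $\Psi$ of size at most $|\Psi|/\mu$ its *atoms*. By Lemma 4.4(b), each atom has size greater than $|\Psi|/L$. Hence there are at most $L$ atoms. Write $\Psi=h(\text{atoms})$, where $h$ is a read-once De Morgan formula.

Take an input attaining $C(\Psi)$. Let $I$ be an inclusion-minimal set of atoms whose values on this input force $h$. Then $C(\Psi)\le\sum_{A\in I}C(A)$. By the choice of $\Psi$, the atoms outside $I$ have total size at most $|\Psi|/4$.

Negate $h$ if necessary so that the forced value is 1, and push all negations to the leaves. A minimal 1-certificate of a read-once formula never uses both children of an OR gate. So if the atoms outside $I$ are replaced by *any* constants, every OR gate has a constant child. The formula $h$ then becomes a constant or a conjunction of literals.

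Apply the induction hypothesis to the atoms outside $I$. Proposition 4.2(2)–(4) gives
$$\mathsf{ld}(\Psi)\le\frac2\kappa\cdot\frac{|\Psi|}4+Ls_0+\frac{|\Psi|}\mu\le\frac{|\Psi|}{\kappa}.$$
This contradicts Lemma 4.4(a). ∎

For the full binary basis we use the *formal degree* $D$. It equals 1 at a leaf, adds at a gate of AND type, and takes the maximum at a gate of XOR type. Clearly $\deg\Phi\le D(\Phi)\le|\Phi|$.

**Lemma 4.7.** *For every power of two $\kappa$, every formula over the full binary basis satisfies $\mathsf{ld}(\Phi)\le|\Phi|/\kappa+2^{O(\log^5\kappa)}$.*

*Proof.* We induct as before. Assume that $\mathsf{ld}(A)\le2|A|/\kappa+s_0$ for every such formula $A$, where $s_0\ge1$. Let $s_1=2^{O(\log^3\kappa)}$, with $s_1\ge1$, be the additive term in Lemma 4.6 for the parameter $8\kappa^2$. Put
$$\mu=8\kappa s_1,\qquad L=\mu\kappa,\qquad t=8\kappa Ls_0,\qquad s=tL^{3\log\kappa}.$$
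Then $\log s=\log s_0+O(\log^4\kappa)$, so it suffices to show that $\mathsf{ld}(\Phi)\le|\Phi|/\kappa+s$.

Let $\Phi$ be a smallest counterexample. All its gates depend on both inputs. Let $\Psi$ be given by Lemma 4.5 with $c=D$. Explore $\Psi$ from its root as follows.

- At a subformula of size at most $|\Psi|/\mu$, stop and call it an *atom*.
- Otherwise, at a gate of AND type, explore both children.
- Otherwise, explore one child of largest formal degree, and call the other child a *pendant*.

Every explored child has more than a $1/\kappa$ fraction of the size of its parent. For AND type this is Lemma 4.4(b). For a gate $B$ of XOR type with explored child $A$, Lemma 4.4(a) gives
$$|A|\ge D(A)=D(B)\ge\mathsf{ld}(B)>|B|/\kappa.$$
Hence each atom has size greater than $|\Psi|/L$, and there are at most $L$ atoms. By construction, $D(\Psi)$ is the sum of the formal degrees of the atoms. By the choice of $\Psi$, the pendants have total size at most $|\Psi|/4$.

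The explored gates of XOR type form maximal paths, each ending above an atom or above a gate of AND type. There are at most $2L$ such paths. Each path adds to its input a formula $\Lambda$, namely the sum of its pendants and a constant. By the induction hypothesis,
$$\sum_\Lambda\mathsf{ld}(\Lambda)\le\frac2\kappa\cdot\frac{|\Psi|}4+2Ls_0\le\frac{3|\Psi|}{4\kappa}.$$

Once every $\Lambda$ is replaced by a constant, $\Psi$ is a De Morgan formula in at most $L$ atoms. Each atom has degree at most $|\Psi|/\mu$. By Lemma 4.6 and Proposition 4.2(3), this formula has list degree at most
$$\frac{|\Psi|}{\mu}\Big(\frac L{8\kappa^2}+s_1\Big)=\frac{|\Psi|}{4\kappa}.$$
Proposition 4.2(2) now gives $\mathsf{ld}(\Psi)\le|\Psi|/\kappa$. This contradicts Lemma 4.4(a). ∎

### 4.3 Gates of Larger Fan-in

**Lemma 4.8.** *For every $k\ge2$ and $\gamma>0$, there is an $s$ such that every formula of fan-in at most $k$ satisfies $\mathsf{ld}(\Phi)\le\gamma|\Phi|+s$.*

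*Proof.* Call $\gamma$ *admissible* if such an $s$ exists. The value 1 is admissible. Suppose that the infimum $\gamma_0$ of the admissible values is positive, and put $\rho=\gamma_0/(2k)$.

*Choice of constants.* By Lemma 4.7, we can fix $\theta\in(0,1)$ so small that the following holds. For every $r\ge2^{(\log\theta/\log\rho-1)/2}$, each binary formula with at most $r$ leaves has list degree at most $\rho\gamma_0r/4$.

Choose $\beta$ and $\gamma$ with
$$\gamma_0/2\le\beta<\gamma_0<\gamma,\qquad \gamma-\beta\le\tfrac34\gamma_0\rho\theta.$$
Let $s_0\ge1$ be an additive term for $\gamma$, and put $s=ks_0/(\rho\theta)$. Since $\beta$ is not admissible, some formula has $\mathsf{ld}(\Phi)>\beta|\Phi|+s$. Among the smallest such formulas, choose $\Phi$ with the most gates. Here every gate has fan-in at least two.

*Gates are balanced.* We claim that each gate $\Psi$, other than a binary gate of XOR type, has two children of size at least $\rho|\Psi|$. For binary gates this follows from Lemma 4.4(b).

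Suppose the claim fails for a gate of fan-in at least three. The children other than the largest child $A$ then have total size at most $\beta|\Psi|$. Fix $V$. There are two cases.

- At some point of $V$, the values of the small children make the gate independent of $A$. Testing for these values settles $\Psi$ with degree at most $\beta|\Psi|$. We finish as in Lemma 4.4(a).
- Otherwise, $\Psi=A+\Psi|_{A=0}$ on $V$. Making this replacement gives a formula of the same size with one more gate, which is not a counterexample.

In both cases $\Phi$ is settled on $V$ with degree at most $\beta|\Phi|+s$. This proves the claim.

*A binary part of $\Phi$.* Regard each maximal connected set of binary gates of XOR type as one *sum*. By Lemma 4.4(a), a sum $\Psi$ has degree greater than $\beta|\Psi|$. So one of its terms has size greater than $\beta|\Psi|\ge\rho|\Psi|$.

Explore $\Phi$ from the root. At a sum, move to such a term. At any other gate, move to its two largest children. Stop at subformulas of size at most $\theta|\Phi|$, and call them atoms.

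Each move keeps at least a $\rho$ fraction of the size, and no two consecutive moves are made at sums. Thus every atom has size greater than $\rho\theta|\Phi|$, and the number $r$ of atoms satisfies
$$2^{(\log\theta/\log\rho-1)/2}\le r\le1/(\rho\theta).$$
Let $a\ge r\rho\theta|\Phi|$ be their total size.

*Settling $\Phi$.* Group the unexplored terms of each sum into one formula. The unexplored part then consists of at most $kr$ formulas, of total size $|\Phi|-a$. After settling them, we are left with a binary formula in the atoms. Hence
$$\begin{aligned}\mathsf{ld}(\Phi)&\le\gamma(|\Phi|-a)+krs_0+\theta|\Phi|\cdot\rho\gamma_0r/4\\&\le\gamma|\Phi|-\tfrac34\gamma_0a+s\\&\le\beta|\Phi|+s.\end{aligned}$$
This is a contradiction. ∎

### 4.4 Lower Bounds for Bipartite Formulas

*Proof of Theorem 1.3.* In Lemma 4.7, choose $\log\kappa=\Theta(\log^{1/5}S)$ small enough that the additive term is at most $\sqrt S$. For larger fan-in, use Lemma 4.8. Lemma 4.3 turns both bounds into decision lists. ∎

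*Proof of Theorem 1.1.* Let a binary formula for $\mathsf{HAM}_n$ have $S\le n^2$ leaves, each of rank at most $r=n^{O(1)}$. Note that a bipartite leaf has rank at most one. Let $\lambda$ be the list degree of the formula. Theorem 1.2 and Lemma 4.3 give
$$(Sr+1)^{2\lambda}>2^{n/200},$$
so $\lambda=\Omega(n/\log n)$. Since $S\ge\lambda$, Theorem 1.3 yields
$$S\ge\lambda\cdot2^{\Omega(\log^{1/5}S)}=n\cdot2^{\Omega(\log^{1/5}n)}.$$

For fan-in $k$, suppose that $S\le Kn$ for a fixed integer $K$ and infinitely many $n$. Fix $\varepsilon\in(0,1/2)$ with $2H(\varepsilon)K<1/200$. By Lemma 4.8, $\lambda\le\varepsilon Kn$ for large $n$. Lemma 4.3 with $r=1$ gives $\mathsf{lr}(\mathsf{HAM}_n)\le2^{2H(\varepsilon)Kn}$. This contradicts Theorem 1.2. ∎

## 5 Coordinate-wise Decomposable Projective Dimension

We now let inputs range over a field $\mathbb F$. Following [DKS16], we attach a subspace to each value of each coordinate. We require this subspace to vary linearly with the value.

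**Definition 5.1.** A *decomposable assignment* consists of an integer $s_v\ge0$ for each variable $v$, together with a subspace $W$ of $\bigoplus_v(\mathbb F^{s_v}\oplus\mathbb F^{s_v})$. A point $a$ receives the subspace
$$\phi(a)=\bigoplus_v\{(u,a_vu):u\in\mathbb F^{s_v}\}.$$
The assignment *realizes* a polynomial $P$ if $P(a)=0$ exactly when $\phi(a)\cap W\ne\{0\}$. We write $\mathsf{cpd}(P)$ for the least ambient dimension $2\sum_vs_v$ of such an assignment.

### 5.1 Relation to Branching Program Size

The *weight* of a square matrix $M=M_0+\sum_vvM_v$ is $\sum_v\operatorname{rank}M_v$.

**Proposition 5.2.** *Let $P\neq0$ have an algebraic branching program of size $s$. Then $\pm P$ is the determinant of a matrix of weight at most $s$, and $\mathsf{cpd}(P)\le2s$.*

*Proof.* Let $N$ be the labelled adjacency matrix of the program. Then $P$ is an entry of $(I-N)^{-1}$, and $\det(I-N)=1$. So $\pm P=\det M$ for a submatrix $M$ of $I-N$. Each edge contributes at most one to the weight of $M$.

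Write $M=M_0+UXQ$. Here $U$ and $Q$ are constant, and $X$ is diagonal with each $v$ repeated $s_v=\operatorname{rank}M_v$ times. Put
$$W=\{(Q\xi,u'):M_0\xi+Uu'=0\}.$$
Then $\phi(a)\cap W$ consists of the vectors $(Q\xi,X(a)Q\xi)$ with $M(a)\xi=0$. Such a vector is non-zero whenever $\xi\ne0$. Otherwise we would have $Q\xi=0$ and $M_0\xi=0$, so $\det M$ would vanish identically. ∎

### 5.2 Lower Bounds beyond Counting

Let $K$ be a field. Let $\mathcal B\subseteq K[z_1,\dots,z_\ell]$ be the space of polynomials of degree less than $\Delta$ in each variable. For a $K$-subspace $E$ of $K(z)$, let $E\mathcal B$ be the span of all products of an element of $E$ with an element of $\mathcal B$.

A matrix of weight $s$ has about $s^2$ essential parameters, which is the source of Nechiporuk's bound. The next lemma shows that, after multiplication by $\mathcal B$, it behaves as if it had about $(s/\Delta)^2$. The relations used in the proof are the linear relations among cofactors that appear in the Gulliksen–Negård complex [GN72].

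**Lemma 5.3.** *Let $M=M_0+\sum_{i=1}^\ell z_iM_i$ be a matrix over $K$ of weight $s$, with $\det M\ne0$. Let $E$ be the $K$-span of $1$ and the entries of $M^{-1}$. Then*
$$\dim(E\mathcal B)\le\Delta^\ell+s\Delta^{\ell-1}+s^2\Delta^{\ell-2}.$$

*Proof.* Extending scalars does not change the dimension, so let $K$ be algebraically closed. The space $\mathcal B$ is invariant under translations of $z$. We may therefore assume that $M_0$ is invertible.

*Normal form.* Write $M=M_0+UZQ$, where $Z$ is an $s\times s$ diagonal matrix whose $a$-th entry is $z_{c(a)}$. We call $c(a)$ the *colour* of $a$. Put $t_i=1/z_i$, $T=Z^{-1}$ and $A=QM_0^{-1}U$. The Woodbury identity gives
$$M^{-1}=M_0^{-1}-M_0^{-1}U\,R\,QM_0^{-1},\qquad\text{where } R=(T+A)^{-1}.$$
So $E$ lies in the span $E'$ of $1$ and the entries of $R$. Moreover, $\mathcal B$ is a monomial multiple of the span of the $t^e$ with $0\le e_i<\Delta$. It suffices to bound $\dim\sum_et^eE'$, with $e$ in this range.

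*Generic $A$.* Multiply through by $\det(T+A)$. The dimension is then the rank of a matrix whose entries are polynomials in the entries of $A$. Thus it suffices to prove the bound on a Zariski-dense set of matrices $A$.

Assume that each diagonal block of $A$, indexed by one colour, has distinct eigenvalues. Conjugation by a constant block-diagonal matrix fixes $T$ and preserves $E'$. So we may assume that each of these blocks is diagonal, with distinct diagonal entries $\alpha_a$.

*Relations.* From $(T+A)R=I=R(T+A)$ we obtain
$$t_{c(a)}R_{ab}=\delta_{ab}-(AR)_{ab}\in E',\qquad t_{c(b)}R_{ab}=\delta_{ab}-(RA)_{ab}\in E'. \tag{2}$$
If $a\ne b$ have the same colour, subtracting these equations gives
$$(\alpha_a-\alpha_b)R_{ab}=\sum_{u:\,c(u)\ne c(a)}(R_{au}A_{ub}-A_{au}R_{ub}).$$
Hence $E'$ is spanned by $1$, the entries $R_{aa}$, and the entries $R_{ab}$ with $c(a)\ne c(b)$.

If $e_{c(a)}>0$ or $e_{c(b)}>0$, then (2) places $t^eR_{ab}$ in $t^{e'}E'$, where $e'$ is obtained by lowering one coordinate of $e$. By induction on $\sum_ie_i$, the space $\sum_et^eE'$ is spanned by

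- the monomials $t^e$;
- the products $t^eR_{aa}$ with $e_{c(a)}=0$;
- the products $t^eR_{ab}$ with $c(a)\ne c(b)$ and $e_{c(a)}=e_{c(b)}=0$.

These three families have at most $\Delta^\ell$, $s\Delta^{\ell-1}$ and $s^2\Delta^{\ell-2}$ members, respectively. ∎

We now turn to the polynomial $F$ of (1). It is irreducible, because it is monic of degree one in $x_\emptyset$.

**Lemma 5.4.** *Suppose that $\det M=F^kG$, where $F\nmid G$ and $k$ is non-zero in $\mathbb F$. Then $M$ has weight at least $m\Delta(\sqrt n-1)$.*

*Proof.* Fix $j\in[m]$ and write $z_i=z_{ij}$. Let $K$ be the field generated over $\mathbb F$ by all the other variables. Let $s$ be the sum of the ranks of the coefficient matrices of $z_1,\dots,z_\ell$. Put $w^I=\prod_{i\in I}w_i$.

By Jacobi's formula, the space $E$ of Lemma 5.3 contains
$$g_I=\frac{\partial\det M/\partial x_I}{\det M}=\frac{kw^I}{F}+\frac{\partial G/\partial x_I}{G}$$
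for every $I$. We claim that a relation
$$b_\emptyset+\sum_{I\ne\emptyset}b_Ig_I=0,\qquad b_I\in\mathcal B,$$
forces every $b_I$ to be zero.

By Gauss's lemma, $F$ is irreducible in $K[z]$ and does not divide $G$ there. Multiplying the relation by $FG$ shows that $F$ divides $\sum_{I\ne\emptyset}b_Iw^I$. Write
$$\sum_{I\ne\emptyset}b_Iw^I=bF=\sum_I(bx_I)\,w^I. \tag{3}$$
In each $z_i$, the left side has degree less than $2\Delta$, while $F$ has degree $\Delta$. Hence $b\in\mathcal B$.

The polynomials $z^ew^I$ with $0\le e_i<\Delta$ have distinct leading monomials, so they are linearly independent over $K$. Comparing the terms with $I=\emptyset$ in (3) gives $bx_\emptyset=0$. Thus $b=0$, then $b_I=0$ for $I\ne\emptyset$, and finally $b_\emptyset=0$. This proves the claim.

It follows that $\dim(E\mathcal B)\ge n\Delta^\ell$. By Lemma 5.3,
$$n\le1+s/\Delta+(s/\Delta)^2\le(1+s/\Delta)^2,$$
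so $s\ge\Delta(\sqrt n-1)$. The $m$ choices of $j$ involve disjoint sets of variables. Summing over $j$ proves the lemma. ∎

*Proof of Theorem 1.4.* Note that $m\Delta\sqrt n=\Theta(n^{3/2}d/\log^2n)$. The lower bound for programs follows from Proposition 5.2 and Lemma 5.4 with $k=1$.

For the upper bound, compute $w_i$ by $m$ parallel paths of $\Delta$ edges each. Split $[\ell]$ into two halves whose sizes differ by at most one. With $O(\sqrt n)$ such gadgets, create a node for each subset $I$ of the first half, reached from the source with weight $w^I$. Similarly, create a node for each subset $J$ of the second half, reaching the sink with weight $w^J$. Join $I$ to $J$ by an edge labelled $x_{I\cup J}$. The size is $O(m\Delta\sqrt n+n)=O(m\Delta\sqrt n)$. By Proposition 5.2, the same upper bound holds for $\mathsf{cpd}(F)$.

Finally, suppose an assignment realizes $F$ with $s=\sum_vs_v<m\Delta(\sqrt n-1)$. Write $W$ as the kernel of a block matrix $[\,B\ \ B'\,]$. Then $F(a)=0$ exactly when the $s$ columns of $B+B'X(a)$ are linearly dependent, where $X$ is diagonal with each $v$ repeated $s_v$ times.

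Since $F$ is non-zero at some point, some $s\times s$ minor $P$ of $B+B'X$ is a non-zero polynomial. It is the determinant of a matrix of weight at most $s$, and it vanishes at every zero of $F$.

Substitute $x_\emptyset-F$, which does not involve $x_\emptyset$, for $x_\emptyset$ in $P$. The result has degree at most $sd<n^2d^2<|\mathbb F|$ and vanishes at every point. So it is the zero polynomial, and $F$ divides $P$. The multiplicity $k$ of $F$ in $P$ is at most $s$, hence is non-zero in $\mathbb F$. This contradicts Lemma 5.4. ∎

## 6 Discussion & Conclusion

We obtained a super-linear lower bound in graph complexity for formulas over every finite basis. We also obtained a bound for algebraic branching programs that multiplies Nechiporuk's count by the degree, up to a logarithmic factor.

We did not prove a super-linear bound on $\mathsf{pd}$ itself. Theorem 1.1 establishes a statement that any such bound over $\mathbb F_2$ would imply. A natural next case is that of bipartite branching programs of bounded width. These can count modulo 2 and modulo 3 at once, and we do not know how to describe them by tests of low rank over one field.

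We do not expect the exponent $1/5$ to be optimal. It would be interesting to determine the largest list degree of a formula of size $S$, and to prove a bound of $n^{1+\Omega(1)}$ for bipartite formulas.

The gain in Theorem 1.4 comes from large individual degree, so the theorem says nothing about Boolean programs. Improving Nechiporuk's bound for those programs remains open.
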